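\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fri{{\mathfrak i}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fso{{\mathfrak{so}}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cP{{\mathcal P}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\Id{{\rm id}}
\newcommand\proj{{\rm pr}}
\newcommand\vol{{\rm vol}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\newcommand\proof{{\sl Proof. }}
\newcommand{\qed}{\hspace*{\fill}\hbox{$\Box$}\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{de}[theo]{Definition}
\newtheorem{re}[theo]{Remark}
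\newtheorem{co}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\begin{document}
\title{Undecidability of the holonomy problem\\ for indefinite metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}\noindent
We show that, for all sufficiently large $p$ and $q$, no algorithm decides whether a Berger subalgebra of $\fso(p,q)$ is a holonomy algebra, and none decides whether it is the holonomy algebra of a complete metric. Berger algebras that are not holonomy algebras exist already in index three.
\end{abstract}

\section{Introduction}
The holonomy algebras of Riemannian manifolds are known, and so are those of Lorentzian manifolds. In both cases a computation in linear algebra tells whether a given subalgebra of the orthogonal Lie algebra occurs. We will see that this test fails in index three, and that in large index there is no test at all.

Let us recall the test. For a pseudo-Euclidean space $V$ and a subalgebra $\fh\subset\fso(V)$ put
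$$\cK(\fh)=\{R\in\textstyle\bigwedge^2V^*\otimes\fh\mid R(x,y)z+R(y,z)x+R(z,x)y=0\}.$$
The values of all $R\in\cK(\fh)$ span an ideal $\underline\fh$ of $\fh$, and $\fh$ is called a Berger algebra if $\underline\fh=\fh$. By the theorem of Ambrose and Singer \cite{AS}, every holonomy algebra is a Berger algebra. As usual, $\fh$ is called indecomposable if it leaves invariant no non-degenerate subspace other than $0$ and $V$.

Classifications of holonomy algebras proceed in two steps. One lists the indecomposable Berger algebras of some class, and then one constructs metrics. This has been done for irreducible algebras \cite{Be,Br}, in Lorentzian signature \cite{Le,Ga1}, and for pseudo-K\"ahlerian manifolds of index two \cite{Ga2}. For subalgebras of $\fg_{2(2)}\subset\fso(4,3)$ the starting point was Kath's classification of the indecomposable symmetric spaces \cite{Ka}, whose holonomy algebras are abelian and act nilpotently. Fino and Kath then listed all indecomposable Berger algebras \cite{FK1}, and metrics were constructed in \cite{FK2,Vo}. Further series of Berger algebras are realised in \cite{BT}. In none of these cases did the second step remove an algebra from the list. It is known that the lists become very large as the index grows, see \cite{GL} and, for symmetric spaces, \cite{KO}. This left open the possibility that Berger's criterion characterises holonomy algebras in every signature. We are not aware of an earlier counterexample.

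Our aim is to show that the second step cannot be carried out in general. We first give an indecomposable Berger algebra of dimension nine in $\fso(3,19)$ that is not a holonomy algebra (Theorem~\ref{T3}). Then we associate with every system of polynomial partial differential equations a nilpotent Berger algebra. It is a holonomy algebra if and only if the system has a local solution, and it is the holonomy algebra of a complete metric if and only if the system has an entire solution (Theorem~\ref{Tuniv}). The main result is stated in Section~\ref{Sfinal}. For example, it yields a fixed signature and Berger algebras $\fh_t$, depending affinely on $t\in\RR$, such that $\fh_t$ is a holonomy algebra exactly if $t$ is a prime number. The primes can be replaced by any recursively enumerable set of integers. There is a similar statement for complete metrics, which also holds in the real-analytic category.

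All our algebras annihilate an isotropic subspace $N\subset V$. Hence the manifold has a submersion to $U=N^*$ with parallel differential, and $N^\perp/N$ carries a connection with some holonomy algebra $\fg$. We choose $\fh$ such that the first Bianchi identity imposes conditions of a simple kind on this connection: on certain planes in $U$ its curvature has to lie in prescribed ideals of $\fg$. The second Bianchi identity then gives linear differential equations for the components of the curvature, and the Ricci identity gives quadratic equations. Every polynomial system can be written in these terms.

Galaev observed that the holonomy of $N^\perp/N$ can be arbitrary once $\dim N\ge2$, see \cite{GL}. Our metrics are Walker metrics of the same general kind as his. The use of the sine function to pass from Hilbert's tenth problem to analysis goes back to Richardson \cite{Ri}, and undecidable problems for algebraic differential equations are studied in \cite{Ad,DL}. What is new here is the translation of such equations into holonomy problems.

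The index needed for undecidability is very large, and we do not try to reduce it. The first half of the main result uses metrics that are smooth but not analytic. We do not prove undecidability for analytic metrics without the assumption of completeness.

\section{Berger algebras that annihilate an isotropic subspace}
\subsection{Notation}\label{Snot}
Manifolds are smooth and connected, and complete means geodesically complete. A subalgebra of $\fso(V)$ is a holonomy algebra if an isometry $V\cong T_xM$ identifies it with the holonomy algebra of some pseudo-Riemannian manifold $M$. For $R\in\cK(\fh)$ we write $R(x,y,z,z')=\la R(x,y)z,z'\ra$. Recall that $R(x,y,z,z')=R(z,z',x,y)$.

Let $U$ be a real vector space of dimension at least three, $N:=U^*$, and let $E$ be a pseudo-Euclidean space. We endow $V=N\oplus E\oplus U$ with the scalar product
$$\la\phi+w+X,\phi'+w'+X'\ra=\la w,w'\ra+\phi(X')+\phi'(X).$$
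The annihilator of $N$ in $\fso(V)$ is
$$\fp=\fso(E)\oplus\Hom(U,E)\oplus\textstyle\bigwedge^2N,$$
where $(A,\mu,\beta)$ acts by $w\mapsto Aw-\mu^*w$ and $X\mapsto\mu X+\beta(X,\cdot)$. The subspace $\bigwedge^2N$ is central in $\fp$, and it is the kernel of the action on $V/N$. For elements of $\Hom(U,E)=N\otimes E$ we have
\begin{equation}\label{Ebr}
[\phi\otimes w,\phi'\otimes w']=\la w,w'\ra\,\phi\wedge\phi'.
\end{equation}

\begin{lm}\label{Lind}
Let $\fh\subset\fp$ be a subalgebra that consists of nilpotent endomorphisms. Suppose that $\fh$ contains $\bigwedge^2N$ and a subspace $\fm\subset\Hom(U,E)$ such that $\fm(U)$ spans $E$. Then $\fh$ is indecomposable.
\end{lm}
\proof The assumptions imply that the common kernel of $\fh$ is $N$. Let $V=V_1\oplus V_2$ be a non-trivial invariant orthogonal decomposition. By Engel's theorem there are vectors $0\ne\phi_i\in V_i\cap N$. Then $\phi_1\wedge\phi_2\in\fh$ maps $V_1$ onto $\RR\phi_2$, a contradiction. \qed

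Suppose that $\fh\subset\fp$ is the holonomy algebra of $M$. Passing to the universal covering we will always assume that $M$ is simply connected. Let $\cP\to M$ be the holonomy bundle. Its fibres are connected. Since $\fh$ acts trivially on $V/N^\perp\cong U$, the $U$-component of the canonical form of $\cP$ comes from a parallel $U$-valued 1-form on $M$. This form is the differential of a submersion $u:M\to U$, which we also regard as a map on $\cP$. At each point of $\cP$ the curvature is an element of $\cK(\fh)$. The Ambrose--Singer theorem says that the values of these elements span $\fh$.

Now let $\fh\to\fg$ be a surjective homomorphism and let $\theta$ be the image of the connection form. Then $d\theta+\frac12[\theta,\theta]$ is the image of the curvature form. In particular, its values span $\fg$.

\subsection{An example of index three}
\begin{theo}\label{T3}
If $p,q\ge3$ and $p+q\ge22$, then $\fso(p,q)$ contains an indecomposable Berger algebra that is not a holonomy algebra.
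\end{theo}
\proof Take $U=\RR^3$ with volume form $\vol$. Let $E_1$ and $E_2$ be two copies of the 8-dimensional space $\End(U)/\RR\cdot\Id$. Put $E=E_1\oplus E_2\oplus E'$, where $\dim E'=p+q-22$, and choose a scalar product of signature $(p-3,q-3)$ on $E$. For $\phi\in N$ let $m_i(\phi):U\to E_i$ send $X$ to the class of $X\otimes\phi$. Define
$$\fm=m_1(N)\oplus m_2(N)\oplus\Hom(U,E'),\qquad\fh=\fm\oplus\textstyle\bigwedge^2N.$$
This is a subalgebra by (\ref{Ebr}), and it is indecomposable by Lemma~\ref{Lind}.

Define $R_i$ by
$$R_i(X,X',X'',w)=\la m_i(\vol(X,X',\cdot))X'',w\ra\qquad(X,X',X''\in U,\ w\in E),$$
by the symmetries of a curvature tensor, and by zero on all other types of arguments. The Bianchi identity holds because the cyclic sum of $X''\otimes\vol(X,X',\cdot)$ is a multiple of the identity. Hence $R_i\in\cK(\fh)$ and $m_i(N)\subset\underline\fh$. The remaining summands of $\fh$ are spanned by decomposable bivectors, and the square of such a bivector is a curvature tensor. Thus $\fh$ is a Berger algebra.

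Let $R\in\cK(\fh)$ and let $m_i(\phi_i(x,y))$ be the $m_i(N)$-component of $R(x,y)$. Denote the $U$-component of $x\in V$ by $\bar x$. The $E_i$-component of the Bianchi identity reads
$$\bar z\otimes\phi_i(x,y)+\bar x\otimes\phi_i(y,z)+\bar y\otimes\phi_i(z,x)\in\RR\cdot\Id.$$
If $\bar x=0$, the left hand side has rank at most two, so it vanishes. Choosing $\bar z\notin\RR\bar y$ we get $\phi_i(x,y)=0$. Thus $\phi_i$ is a 2-form on $U$. Inserting a basis of $U$ we obtain $\phi_i(x,y)=a_i\vol(\bar x,\bar y,\cdot)$ with $a_i\in\RR$.

Assume that $\fh$ is a holonomy algebra. Then $a_1$ and $a_2$ are functions on $\cP$. The projection $\fh\to m_1(N)\oplus m_2(N)$ is a homomorphism onto an abelian Lie algebra. Hence the forms $a_i\,du_k\wedge du_l$ are closed for all $k,l\in\{1,2,3\}$, which implies $da_i=0$. So the projections of all curvature values lie in $\{a_1m_1(\phi)+a_2m_2(\phi)\mid\phi\in N\}$. This space has dimension at most three, whereas $m_1(N)\oplus m_2(N)$ has dimension six. This is a contradiction. \qed

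\section{The standard model}
\subsection{Curvature conditions and their Berger algebras}\label{Scond}
In this section $\fg$ is a Lie algebra with $[\fg,[\fg,\fg]]=0$.
\begin{de}
A curvature condition is a pair $(L,\fri)$, where $L\subset U$ is a subspace of dimension at most two and $\fri\subset\fg$ is an ideal. Let finitely many conditions $(L_j,\fri_j)$ be given. A form $\Omega\in\bigwedge^2U^*\otimes\fg$ is called admissible if $\Omega(L_j,L_j)\subset\fri_j$ for all $j$.
\end{de}
We always put the empty condition $(0,0)$ in the places $j=1,2$. For each $j$ define a representation of $\fg$ on $W_j:=\RR\oplus\fg/\fri_j$ by
\begin{equation}\label{Erho}
\rho_j(a)(s,b)=(0,\ sa+\tfrac12[a,b]).
\end{equation}
Its kernel is $\fri_j$, and it acts by nilpotent endomorphisms. Let $E$ be the orthogonal sum of the split orthogonal modules $E_j=W_j\oplus W_j^*$ and of a trivial module $E'$ of arbitrary signature. We denote the representation on $E$ by $\rho$ and the projection to $W_j$ by $\proj_j$. Put
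\begin{equation}\label{Eh}
\fm=\{\mu\in\Hom(U,E)\mid\proj_j\,\mu(L_j)=0\mbox{ for all }j\},\qquad
\fh=\rho(\fg)\oplus\fm\oplus\textstyle\bigwedge^2N.
\end{equation}
Since $\proj_j$ commutes with $\rho$, this is a subalgebra of $\fp$. It consists of nilpotent endomorphisms and is indecomposable by Lemma~\ref{Lind}. As $\rho$ is faithful, there is a natural homomorphism $\fh\to\fg$. By the choice of $E'$ we can give $V$ any signature $(p,q)$ with $p,q\ge\dim U+\sum_j\dim W_j$.

Note that $\fm$ contains $\Hom(U,E_1)$. Hence (\ref{Ebr}) shows:
\begin{itemize}
\item[$(*)$] A subalgebra of $\fh$ equals $\fh$ if it maps onto $\fg$ and contains each element of $\fm$ modulo $\bigwedge^2N$.
\end{itemize}

\begin{lm}\label{LQ}
For each admissible $\Omega$ and each $\tau\in\RR$ there is a bilinear map $Q:U\times U\to\End(E)$, depending linearly on $(\Omega,\tau)$, with the following properties.
\begin{itemize}
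\item[{\rm (Q1)}] The map $S:=Q-\frac12\rho(\Omega)$ is symmetric, and its values are self-adjoint and trace-free.
\item[{\rm (Q2)}] The maps $Q(X,\cdot)w$, $X\in U$, $w\in E$, belong to $\fm$.
\item[{\rm (Q3)}] If $\Omega$ is fixed and $\tau$ is large, these maps span $\fm$.
\end{itemize}
\end{lm}
\proof Choose projections $U\to L_j$, $X\mapsto X_{(j)}$, and put
$$S_j(X,X')=-\tfrac12\rho_j\big(\Omega(X,X'_{(j)})+\Omega(X',X_{(j)})\big).$$
For $X'\in L_j$ admissibility gives $S_j(X,X')=-\frac12\rho_j(\Omega(X,X'))$. Let $S^0$ act on $E_j$ by $S_j\oplus S_j^*$ and on $E'$ by zero.

Next choose a basis $(w_\alpha)$ of $E$ that consists of bases of the spaces $W_j$, $j\ge3$, and of a basis of $\bigcap_{j\ge3}\ker\proj_j$. This intersection contains $E_1$, so we can take all $w_\alpha$ isotropic. Let $q_\alpha$ be a symmetric bilinear form on $U$ whose radical is $L_j$ if $w_\alpha\in W_j$, $j\ge3$, and zero otherwise. Put
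$$S^1(X,X')=\sum_\alpha q_\alpha(X,X')\la\,\cdot\,,w_\alpha\ra w_\alpha,\qquad Q=\tfrac12\rho(\Omega)+S^0+\tau S^1.$$
Then (Q1) holds. For $X'\in L_j$ we have $\proj_jQ(X,X')=0$, which is (Q2). The linear map $U\otimes E\to\fm$, $X\otimes w\mapsto S^1(X,\cdot)w$ is onto. Surjectivity is an open condition, so (Q3) follows. \qed

\begin{pr}\label{PK}
\begin{enumerate}
\item For $R\in\cK(\fh)$ the image $\Omega(x,y)\in\fg$ of $R(x,y)$ depends only on the $U$-components of $x$ and $y$, and $\Omega$ is admissible.
\item If the values of all admissible forms span $\fg$, then $\fh$ is a Berger algebra.
\end{enumerate}
\end{pr}
\proof (1) Since $\fh N=0$, we have $R(x,\cdot)=0$ for $x\in N$. Let $x$ lie in $E'$ or in some $E_j$, and choose $l\in\{1,2\}$ with $x\perp E_l$. For $w,w'\in E_l$ and $y\in V$,
$$R(x,y,w,w')=-R(y,w,x,w')-R(y,w',w,x).$$
Both terms on the right vanish, because $\fh x\perp E_l$ and $\fh E_l\perp x$. As $\fg$ acts faithfully on $E_l$, we get $\Omega(x,y)=0$. Now let $X,X'\in L_j$ and $w\in W_j$. The $W_j$-components of $R(X',w)X$ and $R(w,X)X'$ vanish by (\ref{Eh}). So the Bianchi identity gives $\rho_j(\Omega(X,X'))w=0$.

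(2) Let $\Omega$ be admissible and take $Q$ as in Lemma~\ref{LQ}. Put
$$R(X,X',w,w')=\la\rho(\Omega(X,X'))w,w'\ra,\qquad R(w,X,X',w')=-\la Q(X,X')w,w'\ra.$$
By (Q1) these formulas are compatible with the symmetries of a curvature tensor. We let all components vanish that are not determined by them. The Bianchi identity amounts to $Q(X,X')-Q(X',X)=\rho(\Omega(X,X'))$, which also follows from (Q1). We have $R(X,X')=\rho(\Omega(X,X'))$, $R(w,X)=-Q(X,\cdot)w\in\fm$ and $R(w,w')\in\bigwedge^2N$. Thus $R\in\cK(\fh)$, and $\underline\fh=\fh$ by (Q3) and $(*)$. \qed

\subsection{Identities on the holonomy bundle}\label{Sid}
Suppose that the algebra (\ref{Eh}) is a holonomy algebra, and let $\theta$ be the $\fg$-valued form on $\cP$ from Section~\ref{Snot}. By Proposition~\ref{PK} its curvature is the pull-back under $du$ of an admissible form $\Omega$ that depends on the point of $\cP$. So for $X,X'\in U$ we have a function $\Omega(X,X'):\cP\to\fg$. The values of these functions span $\fg$.

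For $F:\cP\to\fg$ put $DF=dF+[\theta,F]$. If $DF$ vanishes on $\ker du$, we write $\nabla_XF$ for its value on any vector that is mapped to $X$ by $du$. Contracting the second Bianchi identity with vectors in $\ker du$ we see that this applies to $F=\Omega(X,X')$. Moreover,
\begin{equation}\label{EB2}
\nabla_X\Omega(X',X'')+\nabla_{X'}\Omega(X'',X)+\nabla_{X''}\Omega(X,X')=0.
\end{equation}
On components in $\fg/[\fg,\fg]$ the operator $D$ is the usual differential.

\begin{lm}\label{Lcomm}
Let $\fri\subset\fg$ be an ideal and let $X_1,X_2,X_1',X_2'\in U$ be linearly independent. If $\Omega(X_i,X'_l)\in\fri$ on $\cP$ for $i,l\in\{1,2\}$, then $[\Omega(X_1,X_2),\Omega(X_1',X_2')]\in\fri$.
\end{lm}
\proof Work modulo $\fri$ and put $F=\Omega(X_1',X_2')$. Then (\ref{EB2}) gives $\nabla_{X_1}F=\nabla_{X_2}F=0$. Extend $X_1,X_2$ to a basis $(X_i)$ of $U$. Then $DF=\sum_{i\ge3}\nabla_{X_i}F\,du_i$, so the 2-form $D^2F$ vanishes on any pair of vectors over $X_1,X_2$. By the Ricci identity its value on such a pair is $[\Omega(X_1,X_2),F]$. \qed

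\subsection{Construction of the standard model}
\begin{pr}\label{Pmodel}
Let $\cD\subset U$ be open and convex. Let $\theta$ be a $\fg$-valued connection form on $\cD$ with holonomy algebra $\fg$ whose curvature $\Omega$ is admissible at every point. Then $\fh$ is the holonomy algebra of a Ricci-flat metric on $N\times E\times\cD$. This metric is complete if $\cD=U$, and it is analytic if $\theta$ is analytic.
\end{pr}
\proof Apply Lemma~\ref{LQ} at each point of $\cD$, with a constant $\tau$ for which (Q3) holds at a base point. We omit $\rho$ from the notation. In coordinates $(v,x,u)\in N\times E\times\cD$ put
$$g=2\,dv(du)+\la dx+\theta x,dx+\theta x\ra+\la S(du,du)x,x\ra.$$
Regard $\phi\in N$ and $w\in E$ as constant vector fields. For $X\in U$ let $\hat X$ be the vector field with components $(0,-\theta(X)x,X)$. The only non-zero brackets between these fields are
$$[\hat X,w]=\theta(X)w,\qquad[\hat X,\hat X']=-\Omega(X,X')x.$$
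Koszul's formula shows that the fields $\phi\in N$ are parallel and that, modulo $N$,
\begin{equation}\label{ELC}
\nabla_{\hat X}w=\theta(X)w,\qquad\nabla_{\hat X}\hat X'=-Q(X,X')x,\qquad\nabla_ww'=\nabla_w\hat X=0.
\end{equation}
Adding suitable sections of $N$ to the fields $\hat X$ we obtain an isometric trivialisation of the tangent bundle by $V$. By (\ref{ELC}) and (Q2) the connection form takes values in $\fh$.

The bundle $N^\perp/N$ carries the pull-back of the connection $\rho(\theta)$. Hence the holonomy algebra maps onto $\fg$. From (\ref{ELC}) we also get, modulo $\bigwedge^2N$,
\begin{equation}\label{ER}
R(w,\hat X)=-Q(X,\cdot)w,\qquad R(w,w')=0.
\end{equation}
By (Q3) and $(*)$ the holonomy algebra equals $\fh$.

Since $R(N,\cdot)=0$ and $\fh V\subset N\oplus E$, the Ricci tensor is the trace of $w\mapsto R(w,\cdot)\,\cdot$ on $E$. By (\ref{ER}) its only components are $-\tr Q(X,X')$, and these vanish by (Q1).

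Along a geodesic $\dot u=X$ is constant, and $x$ solves the linear system
$$\dot x+\theta(X)x=w,\qquad\dot w+\theta(X)w=Q(X,X)x.$$
Finally, $\ddot v$ is a function of $u,x,w$. Hence $g$ is complete if $\cD=U$. \qed

\section{Differential equations and curvature conditions}
\subsection{The Lie algebra of a system}\label{Ssys}
We consider finite systems $\cE$ of polynomial equations in variables $\xi=(\xi_1,\dots,\xi_k)$, $k\ge1$, in unknown functions of $\xi$, and in their partial derivatives. A system may also have $r\ge0$ {\it marks}. A mark is a further finite set of such equations, which will be required only on some non-empty open set.

\begin{de}
A generalised solution of $\cE$ consists of a connected manifold $M$, a submersion $\xi:M\to\RR^k$, and a map $z$ on $M$ that is locally the composition of $\xi$ with a smooth solution of $\cE$. We require that each mark holds on a non-empty open subset of $M$.
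\end{de}

Introducing derivatives and monomials as new unknowns we bring $\cE$ into the following form. The unknown is $z=(z_1,\dots,z_m)$. The equations are
$$\partial z_a/\partial\xi_i=z_b\quad\mbox{for }\iota=(a,i,b)\mbox{ in a finite set }I,$$
together with finitely many equations $q(\xi,z)=0$ of degree at most two. The $\nu$-th mark is the vanishing of an affine map of $(\xi,z)$ with values in a vector space $C_\nu$.

Let $U=U_0\oplus U_1\oplus U_2$, where $U_0$, $U_1$ and $U_2$ have the bases $X_0,\dots,X_k$, $e_1,\dots,e_4$ and $e_5,e_6$. The corresponding coordinates are $u_0,\dots,u_k$ and $p_1,\dots,p_6$. Put $\Lambda=\bigwedge^2U_1$ and $e_{il}=e_i\wedge e_l$. We write the elements of
$$Y=\RR\oplus U_0\oplus\RR^m\oplus\RR^I$$
as $y=(c,\lambda,f,h)$, where $\lambda=(\lambda_0,\dots,\lambda_k)$. We homogenise all equations $q=0$ and all marks by substituting
\begin{equation}\label{Esub}
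\xi_i=\lambda_i/c\quad(1\le i\le k),\qquad z=f/c.
\end{equation}
The marks become linear maps $\ell_\nu:Y\to C_\nu$. Let $B:Y\times Y\to C_0$ be the symmetric bilinear map for which the components of $B(y,y)$ are the quadratic forms
$$c^2q(\xi,z)\qquad\mbox{and}\qquad c\,h_\iota-\lambda_0f_b\quad(\iota=(a,i,b)\in I).$$
Put $C=C_0\oplus\dots\oplus C_r$ and
$$\fg=(Y\otimes\Lambda)\oplus\RR^I\oplus\RR^r\oplus C.$$
Denote the standard bases of $\RR^I$ and $\RR^r$ by $d_\iota$ and $s_\nu$. We define a Lie bracket by
$$[y\otimes e_{12},y'\otimes e_{34}]=B(y,y'),\qquad[y\otimes e_{12},s_\nu]=\ell_\nu(y),$$
all other brackets of summands being zero. Then $[\fg,\fg]\subset C$, and $C$ is central. We will use the ideals
$$\fri=\big(Y\otimes\Span\{e_{13},e_{14},e_{23},e_{24}\}\big)\oplus\RR^I,\qquad\fg_1=(Y_1\otimes\Lambda)\oplus\RR^I\oplus C,$$
where $Y_1=\{c=0,\lambda=0\}\subset Y$.

For a $\fg$-valued form $\Omega$ let $\Omega'$ and $\Omega^s$ be the components in $Y\otimes\Lambda$ and $\RR^r$. For $\iota=(a,i,b)$ let $\delta_\iota$ be the coordinate on $\fg$ that belongs to $d_\iota$. Let $\varphi_\iota$ and $\psi_\iota$ be the coordinates $f_a$ and $h_\iota$ of the component in $Y\otimes e_{12}$. For $X\in U_0$ put $Y_X=\{c=0,\ \lambda\in\RR X\}$, with the additional equation $f=0$ if $X=X_0$.

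In the following conditions $X,X'\in U_0$ and $e,e'\in U_1$ run through the basis vectors and the sums of two different basis vectors.
\begin{itemize}
\item[(C1)] $\Omega'(e,e')\in Y\otimes(e\wedge e')$.
\item[(C2)] $\Omega'(X,e)\in Y_X\otimes(U_1\wedge e)$.
\item[(C3)] $\Omega'(X,X')\in Y_1\otimes\Lambda$, \ $\Omega'(U_2,U)=0$ \ and \ $\Omega^s(U_0+U_1,U)=0$.
\item[(C4)] For each $\iota=(a,i,b)\in I$ we have $\delta_\iota\Omega(X,e_2)=0$ and
$$(\varphi_\iota-\delta_\iota)\Omega(X_i+e_3,e_2)=(\psi_\iota-\delta_\iota)\Omega(X_0+e_3,e_2)=0.$$
\item[(C5)] $\Omega(e_i,e_l)\in\fri$ for $i\in\{1,2\}$ and $l\in\{3,4,5,6\}$.
\end{itemize}
Every subspace of $\fg$ that contains $C$ is an ideal. So this is a finite list of curvature conditions. We denote the associated algebra (\ref{Eh}) by $\fh(\cE)$.

\begin{lm}\label{LBerger}
The algebra $\fh(\cE)$ is an indecomposable Berger algebra.
\end{lm}
\proof The following forms are admissible: the form $(e,e')\mapsto y\otimes e\wedge e'$ on $U_1$, extended by zero, for $y\in Y$; the forms $du_0\wedge du_1\otimes a$ for $a\in\fg_1$; and the forms $dp_5\wedge dp_6\otimes s_\nu$. Their values span $\fg$, so Proposition~\ref{PK} applies. \qed

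\subsection{From metrics to solutions}
\begin{pr}\label{Pnec}
If $\fh(\cE)$ is the holonomy algebra of a simply connected manifold $M$, then $M$ carries a generalised solution $(\xi,z)$ of $\cE$ such that $d\xi$ is parallel. If the metric is analytic, then so are $\xi$ and $z$.
\end{pr}
\proof We work on $\cP$ and use the notation of Section~\ref{Sid}.

{\it The linear equations.} By (C1) we have $\Omega'(e_i,e_l)=y_{il}\otimes e_{il}$, and the pair $(e_i,e_l+e_j)$ shows $y_{il}=y_{ij}$. Thus there is a function $y=(c,\lambda,f,h):\cP\to Y$ with
$$\Omega'(e,e')=y\otimes e\wedge e'\qquad(e,e'\in U_1).$$
Let $X$ be a basis vector of $U_0$. By (C2) we can write $\Omega'(X,e_i)=\Pi_i\wedge e_i$ with $\Pi_i\in Y\otimes U_1$, and $(\Pi_i-\Pi_l)\wedge e_{il}=0$. So the $e_j$-coordinate of $\Pi_i$ is the same for all $i\ne j$. Hence there is a linear map $\Pi:U_0\to Y\otimes U_1$, depending on the point of $\cP$, such that
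$$\Omega'(X,e)=\Pi(X)\wedge e\qquad(X\in U_0,\ e\in U_1).$$
Moreover, $\Pi(X)\in Y_X\otimes U_1$ for the vectors $X$ in (C2). In particular, the $c$-component of $\Pi$ vanishes, and the $\lambda$-component is $X\mapsto X\otimes\eta$ for a function $\eta:\cP\to U_1$.

Now apply (\ref{EB2}) to $\Omega'$. Three vectors of $U_1$ give $\nabla_ey=0$ for $e\in U_1$. Two vectors of $U_1$ and one of $U_2$ show that $y$ is also constant along $U_2$. The triple $(X,e,e')$ gives
$$\nabla_Xy\otimes e\wedge e'=\nabla_e\Pi(X)\wedge e'+e\wedge\nabla_{e'}\Pi(X).$$
The Lie algebra $\End(U_1)$ acts faithfully on $\Lambda$. Therefore
\begin{equation}\label{EPi}
\nabla_e\Pi(X)=\tfrac12\nabla_Xy\otimes e.
\end{equation}
It follows that $c$ is constant and that $\nabla_{X_0}f=0$. It also follows that there is a function $\sigma$ with $\nabla_X\lambda=\sigma X$ and $\nabla_e\eta=\frac\sigma2e$. Thus $d\lambda_i=\sigma\,du_i$ for $i=0,\dots,k$. Since $k\ge1$, differentiation shows that $\sigma$ is constant.

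By (C1) the functionals $\varphi_\iota$ and $\psi_\iota$ vanish on $\Omega(e_3,e_2)$. Hence (C4) gives
$$\varphi_\iota\Omega(X_i,e_2)=\delta_\iota\Omega(e_3,e_2)=\psi_\iota\Omega(X_0,e_2).$$
The outer terms are the $e_1$-coordinates of the $f_a$-component of $\Pi(X_i)$ and of the $h_\iota$-component of $\Pi(X_0)$. Differentiating along $e_1$ and using (\ref{EPi}) we obtain
\begin{equation}\label{Etie}
\nabla_{X_i}f_a=\nabla_{X_0}h_\iota\qquad(\iota=(a,i,b)\in I).
\end{equation}

{\it The constants $c$ and $\sigma$ are not zero.} Recall that the values of $\Omega$ span $\fg$. By (C2) and (C3) the $c$-component of $\Omega'$ is given by $c\,e\wedge e'$ alone. Hence $c\ne0$.

Assume that $\sigma=0$. Then $\lambda$ is constant and $\eta$ is constant along $U_1$. By (C3) the $\lambda$-component of (\ref{EB2}) for $(X,X',e)$ reads
$$X'\otimes\nabla_X\eta\wedge e=X\otimes\nabla_{X'}\eta\wedge e,$$
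so $\eta$ is constant along $U_0$. Equation (\ref{EB2}) for $X$, $e$ and a vector of $U_2$ shows that it is constant along $U_2$. Thus the $\lambda$-components of all values of $\Omega'$ lie in the fixed subspace
$$\lambda\otimes\Lambda+U_0\otimes(\eta\wedge U_1).$$
This is a proper subspace of $U_0\otimes\Lambda$, a contradiction.

{\it The quadratic equations and the marks.} Modulo the centre of $\fg$ we have
$$\Omega(e_1,e_2)=y\otimes e_{12},\qquad\Omega(e_3,e_4)=y\otimes e_{34},\qquad\Omega(e_5,e_6)=\sum_\nu g_\nu s_\nu$$
with functions $g_\nu$ on $\cP$. Since $\fri\cap C=0$, Condition (C5) and Lemma~\ref{Lcomm} give
$$B(y,y)=0,\qquad g_\nu\,\ell_\nu(y)=0\quad(\nu=1,\dots,r).$$
By (C3) the functions $g_\nu$ are the only components of $\Omega^s$. So none of them vanishes identically, and each $\ell_\nu(y)$ vanishes on a non-empty open set.

{\it Conclusion.} The function $y$ is constant on the fibres of $\cP$, so it is a function on $M$. Define $\xi$ and $z$ by (\ref{Esub}). Then $d\xi_i=(\sigma/c)\,du_i$, so $\xi$ is a submersion with parallel differential. The form $dz$ is a combination of $d\xi_1,\dots,d\xi_k$, so $z$ is locally a function of $\xi$. The equations $q=0$ and the marks hold as required. Differentiating $c\,h_\iota=\lambda_0f_b$ along $X_0$ and using (\ref{Etie}) we get $c\,\nabla_{X_i}f_a=\sigma f_b$. This is the equation $\partial z_a/\partial\xi_i=z_b$.

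If the metric is analytic, then radial parallel transport gives analytic local sections of $\cP$. Hence $y$ is analytic. \qed

\subsection{From solutions to metrics}
\begin{pr}\label{Psuf}
Suppose that one of the following holds.
\begin{enumerate}
\item There are no marks, and $\cE$ has a smooth solution $z$ on a non-empty open convex set $D\subset\RR^k$.
\item We have $k=1$, and $\cE$ has a smooth solution $z$ on $\RR$ that satisfies the marks on pairwise disjoint non-empty open intervals $J_1,\dots,J_r$.
\end{enumerate}
Then $\fh(\cE)$ is the holonomy algebra of a Ricci-flat metric on a manifold diffeomorphic to $V$. In the first case the metric can be chosen complete if $D=\RR^k$, and analytic if $z$ is analytic.
\end{pr}
\proof In the first case let $\cD\subset U$ be defined by $(u_1,\dots,u_k)\in D$. In the second case choose $\varepsilon>0$ and non-zero smooth functions $G_\nu$ of compact support such that $J_\nu$ contains the $\varepsilon$-neighbourhood of the support of $G_\nu$. Then let $\cD$ be defined by $|u_1-p_5|<\varepsilon$. On $\cD$ put
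$$y=\big(1,\ (u_0,\dots,u_k),\ z,\ (u_0z_b)_{(a,i,b)\in I}\big),\qquad z=z(u_1,\dots,u_k).$$
Then $B(y,y)=0$ and $G_\nu(p_5)\,\ell_\nu(y)=0$ on $\cD$. Choose a polynomial curve $\kappa:\RR\to\fg_1$ such that the values of $\kappa'$ span $\fg_1$. Write $p=\sum_{i=1}^4p_ie_i$ and define
$$\theta=\tfrac12\,y\otimes(p\wedge dp)-\tfrac12\,p_1p_2\sum_{\iota=(a,i,b)}z_b\,d_\iota\,dp_3+\sum_\nu G_\nu(p_5)\,s_\nu\,dp_6+\kappa(u_0)\,du_1.$$
For $X\in U_0$ and $e,e'\in U_1$ the curvature satisfies
$$\Omega'(e,e')=y\otimes e\wedge e',\qquad\Omega'(X,e)=\tfrac12\,\partial_Xy\otimes p\wedge e,\qquad\Omega^s=\sum_\nu G_\nu'(p_5)\,s_\nu\,dp_5\wedge dp_6.$$
The only other contribution to $\Omega'$ comes from $\kappa'\,du_0\wedge du_1$. This proves (C1)--(C3). We have $\delta_\iota\Omega(X,e_2)=0$, and each of
$$\varphi_\iota\Omega(X_i,e_2),\qquad\psi_\iota\Omega(X_0,e_2),\qquad\delta_\iota\Omega(e_3,e_2)$$
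equals $\frac12p_1z_b$. This proves (C4). For $i\le2<l$ the $C$-component of $\Omega(e_i,e_l)$ is $[\theta(e_i),\theta(e_l)]$. It is a multiple of $B(y,y)$ if $l=3,4$, it is zero if $l=5$, and it is a multiple of $\sum_\nu G_\nu(p_5)\ell_\nu(y)$ if $l=6$. Hence it vanishes, and (C5) holds.

Since $\theta(X_0)=0$, parallel transport in the direction $X_0$ is trivial and $\Omega(X_0,X_1)=\kappa'(u_0)$. So the holonomy algebra of $\theta$ contains $\fg_1$. The quotient $\fg/\fg_1$ is abelian. It is spanned by the classes of the curvature values $y\otimes e_{il}$ and $\sum_\nu G_\nu'(p_5)s_\nu$. Thus the holonomy algebra of $\theta$ is $\fg$, and Proposition~\ref{Pmodel} gives the assertion. \qed

\section{The holonomy problem}
\subsection{Realisation in terms of differential equations}
\begin{theo}\label{Tuniv}
Let $\cE$ be a system of polynomial differential equations on $\RR^k$ without marks. For all sufficiently large $p$ and $q$ there is an indecomposable Berger algebra $\fh(\cE)\subset\fso(p,q)$ of nilpotent endomorphisms with the following properties.
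\begin{enumerate}
\item It is a holonomy algebra if and only if $\cE$ has a smooth solution on a non-empty open subset of $\RR^k$.
\item It is the holonomy algebra of a complete metric if and only if $\cE$ has a smooth solution on $\RR^k$.
\end{enumerate}
Both statements remain true if metrics and solutions are required to be analytic.
\end{theo}
\proof In view of Lemma~\ref{LBerger} and Propositions~\ref{Pnec} and~\ref{Psuf} it remains to show that a complete metric gives an entire solution. Since $d\xi$ is parallel, $\xi\circ\exp_x$ is a surjective affine map $T_xM\to\RR^k$. Composing an affine right inverse of this map with $z\circ\exp_x$ we obtain a solution on $\RR^k$. It is analytic if the metric is. \qed

\begin{re}{\rm
The system need not contain derivatives. So the holonomy problem for analytic metrics contains the question whether a given real algebraic set is non-empty.
}\end{re}

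\subsection{Two systems}\label{Stwo}
We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. It states that for every recursively enumerable set $\Sigma\subset\ZZ$ there is a polynomial $\Phi\in\ZZ[n_1,\dots,n_s]$ such that
$$\Sigma=\{n_1\mid n\in\ZZ^s,\ \Phi(n)=0\}.$$
Fix $\Sigma$ and $\Phi$, and let $t\in\RR$.

The system $\cE_t$ has one variable $\xi$ and the unknowns $\omega$, $w$ and $n_j,a_j,b_j$ for $0\le j\le s$. Its equations are
$$\omega'=0,\qquad(\omega-3)^2+w^2=1,\qquad a_j'=-\omega n_j'b_j,\qquad b_j'=\omega n_j'a_j.$$
It has two marks:
\begin{itemize}
\item[(M1)] $n_j=0$, $a_j=1$ and $b_j=0$ for all $j$;
\item[(M2)] $b_j=0$ for all $j$, \ $n_0=1$, \ $n_1=t$ \ and \ $\Phi(n_1,\dots,n_s)=0$.
\end{itemize}

\begin{lm}\label{LA}
If $\cE_t$ has a generalised solution, then $t\in\Sigma$, and the solution is not analytic. If $t\in\Sigma$, then $\cE_t$ has a smooth solution on $\RR$ that satisfies the marks on disjoint open intervals.
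\end{lm}
\proof For a generalised solution, $\omega$ is a constant in $[2,4]$, and the functions $(a_j+ib_j)e^{-i\omega n_j}$ are constant. By (M1) they equal $1$, so $b_j=\sin(\omega n_j)$. At a point where (M2) holds we have $\sin\omega=0$, hence $\omega=\pi$. At this point all $n_j$ are therefore integers, which shows $t\in\Sigma$. The function $n_0$ equals $0$ on one open set and $1$ on another, so it is not analytic.

Conversely, let $\bar n\in\ZZ^s$ be a zero of $\Phi$ with $\bar n_1=t$, and put $\bar n_0=1$. Choose a smooth function $\chi$ that equals $0$ for $\xi\le0$ and $1$ for $\xi\ge1$. Take $\omega=\pi$, a suitable constant $w$, $n_j=\chi\bar n_j$ and $a_j+ib_j=e^{i\pi n_j}$. \qed

The system $\cE_t'$ has the variables $\xi_1,\dots,\xi_s$ and no marks. Its unknowns are $\omega,w,\tau,w_0$ and $a_j,b_j,w_j$ for $1\le j\le s$. Its equations are
\begin{gather*}
d\omega=0,\qquad(\omega-3)^2+w^2=1,\qquad da_j=-\omega b_j\,d\xi_j,\qquad db_j=\omega a_j\,d\xi_j,\\
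a_j^2+b_j^2=1,\qquad b_j=\xi_j(\xi_j-1)w_j,\qquad\tau=\xi_1-t,\\
w_0\Big(\Phi(\xi)^2+\tau^2+\sum_jb_j^2\Big)=1.
\end{gather*}

\begin{lm}\label{LB}
The system $\cE_t'$ has local analytic solutions for every $t$. If $t\notin\Sigma$, it has an analytic solution on $\RR^s$. If $t\in\Sigma$, it has no smooth solution on $\RR^s$.
\end{lm}
\proof For a solution on $\RR^s$ we have $b_j=\sin(\omega\xi_j+\gamma_j)$ with constants $\gamma_j$. This function vanishes at $\xi_j=0$ and $\xi_j=1$, and $\omega\in[2,4]$. Hence $\omega=\pi$ and $b_j=\pm\sin\pi\xi_j$. Conversely, $\omega=\pi$ and $a_j+ib_j=e^{i\pi\xi_j}$ give an analytic solution of all equations but the last one. The last equation determines an analytic function $w_0$ outside the zeros of the bracket, and it cannot hold at such a zero. These zeros are the points $\xi\in\ZZ^s$ with $\xi_1=t$ and $\Phi(\xi)=0$. \qed

\subsection{Main result}\label{Sfinal}
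By a {\it rational pencil} we mean a family of subalgebras $\fh_t\subset\fso(p,q)$, $t\in\RR$, for which there are rational matrices $A_i,A_i'$ such that the matrices $A_i+tA_i'$ form a basis of $\fh_t$ for every $t$.

\begin{theo}\label{Tmain}
Let $\Sigma\subset\ZZ$ be recursively enumerable. For all sufficiently large $p$ and $q$ there are rational pencils $\fh_t$ and $\fh_t'$ of indecomposable Berger subalgebras of $\fso(p,q)$, consisting of nilpotent endomorphisms, with the following properties.
\begin{enumerate}
\item The algebra $\fh_t$ is the holonomy algebra of a pseudo-Riemannian manifold if and only if $t\in\Sigma$. In this case it is the holonomy algebra of a Ricci-flat metric on $\RR^{p+q}$. It is never the holonomy algebra of an analytic metric.
\item The algebra $\fh_t'$ is the holonomy algebra of a complete pseudo-Riemannian manifold if and only if $t\notin\Sigma$. In this case it is the holonomy algebra of a complete analytic Ricci-flat metric on $\RR^{p+q}$. It is always the holonomy algebra of some analytic metric.
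\end{enumerate}
\end{theo}
\proof Put $\fh_t=\fh(\cE_t)$ and $\fh_t'=\fh(\cE_t')$, choosing the summands $E'$ such that the signature is $(p,q)$. The first statement follows from Lemma~\ref{LA} and Propositions~\ref{Pnec} and~\ref{Psuf}. The second one follows from Lemma~\ref{LB}, Theorem~\ref{Tuniv} and Proposition~\ref{Psuf}.

Both systems have integer coefficients apart from $t$, which occurs only in the affine equations $n_1=t$ and $\tau=\xi_1-t$. Hence the structure constants of $\fg$ are affine functions of $t$ with rational coefficients. The planes and ideals in (C1)--(C5) are rational and do not depend on $t$. By (\ref{Erho}) and (\ref{Eh}) both families are rational pencils. \qed

Subalgebras of a given dimension are points of a Grassmannian. A finite list of conjugacy classes, in which parameters may range over semi-algebraic sets, describes a semi-algebraic subset of it. The preimage of such a subset under a pencil is a finite union of points and intervals. If we take for $\Sigma$ a recursively enumerable set that is not recursive, then Theorem~\ref{Tmain} has the following consequence.

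\begin{co}
Let $p$ and $q$ be sufficiently large. No algorithm decides whether a Berger subalgebra of $\fso(p,q)$, given by a basis of rational matrices, is a holonomy algebra. Moreover, the holonomy algebras in $\fso(p,q)$ do not form a semi-algebraic set, so they cannot be described by a finite list with semi-algebraic parameters. The same holds for the holonomy algebras of complete metrics, of complete analytic metrics, and of Ricci-flat metrics.
\end{co}

\begin{thebibliography}{MMM}
\bibitem[Ad]{Ad} A.~Adler, {\sl Some recursively unsolvable problems in analysis.} Proc. Amer. Math. Soc. {\bf 22} (1969), 523--526.
\bibitem[AS]{AS} W.~Ambrose, I.~M.~Singer, {\sl A theorem on holonomy.} Trans. Amer. Math. Soc. {\bf 75} (1953), 428--443.
\bibitem[Be]{Be} M.~Berger, {\sl Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes.} Bull. Soc. Math. France {\bf 83} (1955), 279--330.
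\bibitem[BT]{BT} A.~Bolsinov, D.~Tsonev, {\sl On a new class of holonomy groups in pseudo-Riemannian geometry.} J. Differential Geom. {\bf 97} (2014), 377--394.
\bibitem[Br]{Br} R.~L.~Bryant, {\sl Recent advances in the theory of holonomy.} S\'eminaire Bourbaki, Ast\'erisque {\bf 266} (2000); arXiv:math/9910059.
\bibitem[DL]{DL} J.~Denef, L.~Lipshitz, {\sl Decision problems for differential equations.} J. Symbolic Logic {\bf 54} (1989), 941--950.
\bibitem[FK1]{FK1} A.~Fino, I.~Kath, {\sl Holonomy groups of $G_2^*$-manifolds.} Trans. Amer. Math. Soc. {\bf 371} (2019); arXiv:1604.00528.
\bibitem[FK2]{FK2} A.~Fino, I.~Kath, {\sl Local type I metrics with holonomy in $G_2^*$.} SIGMA {\bf 14} (2018), 081.
\bibitem[Ga1]{Ga1} A.~S.~Galaev, {\sl Metrics that realize all Lorentzian holonomy algebras.} Int. J. Geom. Methods Mod. Phys. {\bf 3} (2006), 1025--1045.
\bibitem[Ga2]{Ga2} A.~S.~Galaev, {\sl Holonomy classification of Lorentz-K\"ahler manifolds.} J. Geom. Anal. {\bf 29} (2019); see also arXiv:math/0612392.
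\bibitem[GL]{GL} A.~S.~Galaev, T.~Leistner, {\sl Recent developments in pseudo-Riemannian holonomy theory.} In: Handbook of pseudo-Riemannian geometry and supersymmetry, Eur. Math. Soc., 2010, 581--627.
\bibitem[Ka]{Ka} I.~Kath, {\sl Indefinite symmetric spaces with ${\rm G}_{2(2)}$-structure.} J. London Math. Soc. {\bf 87} (2013), 853--876.
\bibitem[KO]{KO} I.~Kath, M.~Olbrich, {\sl On the structure of pseudo-Riemannian symmetric spaces.} Transform. Groups {\bf 14} (2009), 847--885.
\bibitem[Le]{Le} T.~Leistner, {\sl On the classification of Lorentzian holonomy groups.} J. Differential Geom. {\bf 76} (2007), 423--484.
\bibitem[Ma]{Ma} Yu.~V.~Matiyasevich, {\sl Hilbert's tenth problem.} MIT Press, 1993.
\bibitem[Ri]{Ri} D.~Richardson, {\sl Some undecidable problems involving elementary functions of a real variable.} J. Symbolic Logic {\bf 33} (1968), 514--520.
\bibitem[Vo]{Vo} C.~Volkhausen, {\sl Local type II metrics with holonomy in $G_2^*$} and {\sl Local type III metrics with holonomy in $G_2^*$.} Preprints, 2018.
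\end{thebibliography}
\end{document}
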